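\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Claim}{Claim}[Thm]
\newtheorem{Problem}{Problem}
\newenvironment{conds}{\begin{list}{}{\leftmargin=3.4em\labelwidth=2.9em\labelsep=.5em}}{\end{list}}
\newcommand{\cond}[1]{\refstepcounter{equation}\item[\textup{(\theequation)}]\label{#1}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\HH}{\mathrm H}
\newcommand{\bi}{\bar\imath}
\newcommand{\nonM}{\mathsf{non}(\mathsf{meager})}

\title{Cofinitary groups smaller than every mad family}
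\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a maximal cofinitary group can have smaller cardinality than
every infinite maximal almost disjoint family. In the same model this is
also true of a maximal eventually different family of functions, of one of
permutations, and of a partition of the Baire space into compact sets.
Precisely, a c.c.c.\ extension of $L$ satisfies
$\fa_g=\fa_e=\fa_p=\fa_T=\aleph_2$, while $\fa=\fc$ is as large as we wish
(Theorem~\ref{main}). So ZFC proves neither $\fa\le\fa_g$ nor
$\fa\le\fa_e$, and Hru\v s\'ak's question on the consistency of
$\fa_T<\fa$ has a positive answer.

The main tool is a homogeneity principle for side-by-side Laver reals
(Theorem~\ref{pres}).
\end{abstract}

\begin{center}
almost disjointness number, cofinitary group, eventually different family,\\
compact partition, Laver forcing
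\end{center}

\section{Introduction}

The least size $\fa$ of an infinite maximal almost disjoint (mad) family of
infinite subsets of $\omega$ has several relatives, in which maximality is
required only among objects of a special shape. Two functions are
\emph{eventually different} if they agree at only finitely many points. The
least sizes of maximal eventually different families in $\omega^\omega$
and in $\mathrm{Sym}(\omega)$ are denoted by $\fa_e$ and $\fa_p$. A
subgroup of $\mathrm{Sym}(\omega)$ is \emph{cofinitary} if its elements are
pairwise eventually different, and $\fa_g$ is the least size of a maximal
cofinitary group. Finally, $\fa_T$ is the least size of a maximal almost
disjoint family of infinite finitely branching subtrees of
$\omega^{<\omega}$, or equivalently of a partition of $\omega^\omega$ into
compact sets.

J.~Brendle, O.~Spinas and Y.~Zhang \cite{BSZ} showed that
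$\nonM\le\fa_p,\fa_g$. The inequalities $\nonM\le\fa_e$ and $\fd\le\fa_T$
are elementary. Hence each of the four cardinals exceeds $\fa$ in the
random model or in the Cohen model. Whether they can be smaller than $\fa$
has remained open. For $\fa_e$ this is Question~1.1 in L.~Schembecker's
paper \cite{Sche}. For $\fa_T$ it is a problem of M.~Hru\v s\'ak, see
\cite[Problem~218]{Guz}.

The known methods fail for two reasons. The standard forcing for adding a
maximal eventually different family of a prescribed size also adds a mad
family of that size \cite{Sche}. And S.~Shelah's method \cite{Sh} for
making $\fa$ larger than $\fd$ and $\nonM$ refutes maximality by forming an
average of isomorphic names. That argument works for the relatives of $\fa$
too; see \cite{FT} for cofinitary groups.

We prove the following.

\begin{Thm}\label{main}
Assume {\rm CH} and $\diamondsuit(E^{\omega_2}_{\omega_1})$, and let
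$\lambda>\aleph_2$ satisfy $\lambda^{\aleph_1}=\lambda$. Then some c.c.c.\
poset forces
\[
\fa_g=\fa_e=\fa_p=\fa_T=\aleph_2<\fa=\fc=\lambda .
\]
\end{Thm}

Here $E^{\omega_2}_{\omega_1}$ is the set of ordinals below $\omega_2$ of
cofinality $\omega_1$. The assumptions hold in $L$ for $\lambda=\aleph_3$,
so no large cardinals are needed.

The proof shares the theme of homogeneity with work of J.~Brendle and S.~Fuchino \cite{BF}. Their
homogeneity principles express that a single name cannot distinguish
between most injective tuples of generic reals added side by side. In
Sections~6 and~7 of \cite{BF} they keep some of this homogeneity in the
presence of Hechler type reals, by first fixing a structure on $\omega_2$
in a model of CH and then forcing along it. Their principle
$\mathrm{HP}(\aleph_2)$ implies $\fb=\aleph_1$ and fails in our model, so
we need a different one. We add $\lambda$ side-by-side Laver reals for each
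of many ultrafilters. Our principle says that a set which avoids a suitable
\emph{test} for an ultrafilter is almost disjoint from all but countably
many of its Laver reals. Every mad family turns out to supply the tests for
one of these ultrafilters.

Several ingredients are borrowed. Refuting maximality by a set which
imitates the members of the family is Shelah's idea \cite{Sh}. Extending
ultrafilters along a chain of models goes back to A.~Blass and S.~Shelah
\cite{BS}, rank arguments to J.~Baumgartner and P.~Dordal \cite{BD}, and
Lemma~\ref{step}(c) is the argument by which A.~Mathias \cite{Ma} obtains a
happy family from a mad family. The group and the eventually different
family are generic versions of the Borel constructions of H.~Horowitz and
S.~Shelah \cite{HS1,HS2}; see also D.~Schrittesser \cite{Schr}. Forcing a
partition into compact sets by finite approximations appears in A.~Miller
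\cite{Mi}.

Section~\ref{laver} treats the side-by-side Laver forcing. In
Section~\ref{iter} we state an assumption (S) on the ground model and
describe the iterations we use. The homogeneity principle is formulated and
proved in Section~\ref{hom}, and Section~\ref{mad} derives $\fa=\lambda$
from it.

Up to that point half of the iterands are left unspecified. We choose them
in Section~\ref{small} so that the four relatives of $\fa$ become small.
Section~\ref{getS} derives (S) from the assumptions of Theorem~\ref{main},
and Section~\ref{end} collects consequences and questions.

\section{Side-by-side Laver forcing}\label{laver}

All ultrafilters are nonprincipal ultrafilters on $\omega$. Let
$\bar U=\langle U_j:j\in I\rangle$ be a sequence of ultrafilters, possibly
with repetitions. For $t\subseteq I\times\omega$ and $J\subseteq I$ write
$t\res J=t\cap(J\times\omega)$ and $t+(j,k)=t\cup\{(j,k)\}$. The poset
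$\LL(\bar U)$ consists of the pairs $p=(J^p,T^p)$ such that
\begin{conds}
\cond{L1} $J^p\subseteq I$ is finite, and $T^p$ is a family of finite
subsets of $J^p\times\omega$ with a $\subseteq$-least member $s^p$, the
\emph{stem};
\cond{L2} $\{k:t+(j,k)\in T^p\}\in U_j$ for all $t\in T^p$ and $j\in J^p$.
\end{conds}
We let $q\le p$ if $J^q\supseteq J^p$ and $t\res J^p\in T^p$ for all
$t\in T^q$. For $t\in T^p$, the pair
$p_t=(J^p,\{t'\in T^p:t'\supseteq t\})$ is an extension of $p$ with stem
$t$. A generic filter $G$ yields the \emph{Laver reals}
\[
b_j=\{k:(j,k)\in s^p\text{ for some }p\in G\}\qquad(j\in I).
\]
By density they are infinite and pairwise almost disjoint. As usual,
$U\otimes U$ consists of the sets $Y\subseteq\omega^2$ with
$\{n:Y_n\in U\}\in U$, where $Y_n=\{k:(n,k)\in Y\}$.

\begin{Lemma}\label{basic}
{\rm(a)} Conditions $p,q$ are compatible if and only if there are
$t\in T^p$ and $t'\in T^q$ with $t\res J^q=t'\res J^p$. The poset
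$\LL(\bar U)$ is c.c.c.

{\rm(b)} If $Y\in U_j\otimes U_j$ is in the ground model, then for some $m$
we have $(n,k)\in Y$ whenever $n<k$ are in $b_j\setminus m$. In particular,
$b_j$ yields a dominating real.
\end{Lemma}

\begin{proof}
(a) The stem of a common extension provides $t$ and $t'$. Conversely, given
$t$ and $t'$, the finite sets $v$ with
$t\cup t'\subseteq v\subseteq(J^p\cup J^q)\times\omega$,
$v\res J^p\in T^p$ and $v\res J^q\in T^q$ form a common extension. The
c.c.c.\ follows by the $\Delta$-System Lemma.

(b) Given $p$ with $j\in J^p$, take $m$ with $s^p\subseteq J^p\times m$.
Keep those $t\in T^p$ such that, for each $(j,n)\in t$ with $n\ge m$, the
set $Y_n$ is in $U_j$ and contains every $k>n$ with $(j,k)\in t$. This is
an extension of $p$ which forces the first assertion. It follows that the
function sending $n$ to the second element of $b_j$ above $n$ is
dominating.
\end{proof}

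\begin{Lemma}\label{complete}
Let $M\subseteq N$ be transitive models of {\rm ZFC}. Let $\bar U\in N$ be
a sequence of ultrafilters of $N$ such that
$\bar U'=\langle U_j\cap M:j\in I\rangle\in M$. Then
$\LL(\bar U')^M=\LL(\bar U)^N\cap M$, with the same order and the same
compatibility relation. Every dense subset of this poset in $M$ is predense
in $\LL(\bar U)^N$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{basic}(a), only the last assertion needs proof. Let
$\mathcal D\in M$ be dense and $p=(J,T)\in\LL(\bar U)^N$. In $M$ define
\begin{align*}
\Delta_0&=\{s^q\res J:q\in\mathcal D,\ J^q\supseteq J\},\\
\Delta_{\alpha+1}&=\Delta_\alpha\cup
\{t:\{k:t+(j,k)\in\Delta_\alpha\}\in U_j\text{ for some }j\in J\},
\end{align*}
with unions at limits, and let $\Delta$ be the eventual value. If
$s^p\notin\Delta$, the finite sets $t\supseteq s^p$ outside $\Delta$ form a
condition in $M$ with no extension in $\mathcal D$. So $T$ meets $\Delta$.
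By \eqref{L2}, the least $\alpha$ such that $T$ meets $\Delta_\alpha$ is
$0$. Now apply Lemma~\ref{basic}(a).
\end{proof}

\section{Iterations along a system of supports}\label{iter}

The ordinals in $\omega_2\setminus\omega_1$ will be called \emph{stages}. A
\emph{chain on} a stage $\xi$ is a continuous increasing sequence
$\langle A^\xi_\nu:\nu<\omega_1\rangle$ of countable sets with union $\xi$
such that the sets $A^\xi_\nu\cap\omega_1$ are strictly increasing.

Suppose chains on all stages below $\xi\le\omega_2$ are given. A countable
set $A\subseteq\xi$ is a \emph{support} if, for each stage $\delta\in A$,
the set $A\cap\delta$ is a term of the chain on $\delta$. We write
$\gamma(A)=\sup\{\zeta+1:\zeta\in A\}$.

\begin{Lemma}\label{supports}
Initial segments of supports and unions of countable increasing sequences
of supports are supports. Every countable subset of $\xi$ is contained in a
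support $A\subseteq\xi$.
\end{Lemma}

\begin{proof}
The first sentence follows from the definition and the continuity of the
chains. For the second, start from the given set and build countable sets
$B_0\subseteq B_1\subseteq\dots\subseteq\xi$. Arrange that, for each stage
$\delta\in\bigcup_nB_n$ and infinitely many $n$, some term $C$ of the chain
on $\delta$ satisfies $B_n\cap\delta\subseteq C\subseteq B_{n+1}$. Then
$\bigcup_nB_n$ is a support.
\end{proof}

Let (S) be the assertion that there are chains on all stages with the
following properties.
\begin{conds}
\cond{S1} Every $A^\xi_\nu$ is a support.
\cond{S2} For every support $A$ there are $\aleph_2$ even and $\aleph_2$
odd stages $\xi$ with $A^\xi_0=A$.
\cond{S3} Let $\Phi$ assign a countable subset of $\omega_2$ to each
sequence of countable length of countable subsets of $\omega_2$. Then there
is an even stage $\delta$ such that $\Phi(\emptyset)\subseteq A^\delta_0$
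and $\Phi(\langle A^\delta_\mu:\mu\le\nu\rangle)\subseteq A^\delta_{\nu+1}$
for all $\nu<\omega_1$.
\end{conds}
Until the end of Section~\ref{small} we fix such chains and a cardinal
$\lambda=\lambda^{\aleph_1}>\aleph_2$. By \eqref{S1}, each
$A^\xi_\nu\cup\{\xi\}$ is a support. Moreover,
\begin{conds}
\cond{next} if $\delta\in A^\xi_\nu$ is a stage and
$A^\xi_\nu\cap\delta=A^\delta_\mu$, then
$A^\delta_{\mu+1}\subseteq A^\xi_{\nu+1}$.
\end{conds}
Indeed, $A^\xi_{\nu+1}\cap\delta$ is a term of the chain on $\delta$ whose
trace on $\omega_1$ is larger than that of $A^\delta_\mu$.

We consider finite support iterations
$\langle\PP_\xi,\dot\QQ_\xi:\xi<\omega_2\rangle$ which are trivial below
$\omega_1$, with limit $\PP=\PP_{\omega_2}$. Along with $\PP_\xi$ we define
complete subposets $\PP_A$ for the supports $A\subseteq\xi$. For a generic
$G$ let $V_\xi=V[G\cap\PP_\xi]$ and $V_A=V[G\cap\PP_A]$, and let $G(\xi)$
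be the induced filter on $\QQ_\xi$. A $\PP_\xi$-name $u$ for an ultrafilter
is \emph{coherent} if, for each $\nu$, some $\PP_{A^\xi_\nu}$-name is
forced to equal $u\cap V_{A^\xi_\nu}$. We write $U_u$ for the value of $u$.
The iterands have the following form.
\begin{conds}
\cond{even} At an even stage $\xi$ we choose a set $\cU_\xi$ of at most
$\lambda$ coherent $\PP_\xi$-names and let
$\QQ_\xi=\LL(\langle U_u:(u,i)\in\cU_\xi\times\lambda\rangle)$. The Laver
real with index $(u,i)$ is denoted by $b^u_i$.
\cond{odd} At an odd stage $\xi$, $\dot\QQ_\xi$ is a $\PP_{A^\xi_0}$-name
for a $\sigma$-centered poset of size at most $\lambda$.
\end{conds}
Let $\PP_A$ consist of the conditions $p$ with $\mathrm{dom}(p)\subseteq A$
such that each $p(\xi)$ is a $\PP_{A\cap\xi}$-name. Thus $\PP_A$ is the
finite support iteration along $A$ of the posets
$\QQ_\xi\cap V_{A\cap\xi}$. For odd $\xi$ this poset is $\QQ_\xi$ itself.
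For even $\xi$ it is the side-by-side Laver forcing computed in
$V_{A\cap\xi}$ from the traces of the ultrafilters. If $A\subseteq B$, then
$\PP_A\subseteq\PP_B$.

\begin{Lemma}\label{sub}
Let $\xi\le\omega_2$.

{\rm(a)} $\PP_\xi$ is c.c.c.\ and has a dense subset of size at most
$\lambda$.

{\rm(b)} $\PP_A$ is a complete subposet of $\PP_\xi$ for every support
$A\subseteq\xi$.

{\rm(c)} Given countably many conditions in $\PP_\xi$ and countably many
$\PP_\xi$-names for reals, there is a support $A\subseteq\xi$ such that
they are equivalent to conditions in $\PP_A$ and to $\PP_A$-names.
\end{Lemma}

\begin{proof}
We use induction on $\xi$. Part (a) is the usual count, with
$\lambda^{\aleph_0}=\lambda$.

For the successor step of (b), recall the following standard fact (see
\cite{BrFi}). Let $\mathbb R$ be a complete subposet of $\mathbb R'$.
Suppose $\mathbb R'$ forces that $\dot\QQ\in V^{\mathbb R}$ is a subposet
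of $\dot\QQ'$ with the same compatibility relation, and that the dense
subsets of $\dot\QQ$ in $V^{\mathbb R}$ are predense in $\dot\QQ'$. Then
$\mathbb R*\dot\QQ$ is a complete subposet of $\mathbb R'*\dot\QQ'$. This
applies at even stages in $A$ by Lemma~\ref{complete}, and trivially at the
other stages. If $\xi$ is a limit, every $p\in\PP_\xi$ lies in some
$\PP_\zeta$ with $\zeta<\xi$, and a reduction of $p$ to $\PP_{A\cap\zeta}$
is also a reduction to $\PP_A$.

For (c), note that a real or an element of an iterand is described by a
name involving only countably many conditions. (At odd stages, enumerate
$\QQ_\xi$ in $V_{A^\xi_0}$.) Now use the induction hypothesis and
Lemma~\ref{supports}.
\end{proof}

In particular, if $\xi$ is a stage, every real of $V_\xi$ lies in some
$V_{A^\xi_\nu}$.

\section{A homogeneity principle and its preservation}\label{hom}

Let $A$ be a support, and let $\cU(A)$ be the disjoint union of the sets
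$\cU_\delta$ for even stages $\delta\in A$. The family
$\langle b^u_i:u\in\cU(A),\,i<\lambda\rangle$ belongs to $V_A$. Let $e$ be
a finite set and $\bar u\in\cU(A)^e$, with repetitions allowed. For
injective $\bi\in\lambda^e$ and $m\in\omega$ put
\[
\Bx(\bar u,\bi,m)=\prod_{l\in e}\bigl(b^{u_l}_{i_l}\setminus m\bigr)
\subseteq\omega^e .
\]
A statement holds \emph{for almost all $\bi$} if there is a countable
$E\subseteq\lambda$ such that it holds for all injective
$\bi\in(\lambda\setminus E)^e$.
\begin{conds}
\cond{sm1} A set $a\subseteq\omega^e$ is \emph{$\bar u$-small} if for
almost all $\bi$ there is $m$ with $a\cap\Bx(\bar u,\bi,m)=\emptyset$.
\cond{sm2} A sequence $\varphi=\langle\varphi_k:k\in\omega\rangle$ of
subsets of $\omega^e$ is \emph{$\bar u$-small along} an ultrafilter $U$ if
for almost all $\bi$ there is $m$ with
$\{k:\varphi_k\cap\Bx(\bar u,\bi,m)=\emptyset\}\in U$.
\end{conds}
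\emph{Large} means not small. We allow $e=\emptyset$; then $\omega^e$ is a
singleton and a set is large if it is nonempty. By the c.c.c., $E$ can
always be taken in $V$. For $\varphi\in V_A$, condition \eqref{sm2} depends
only on $U\cap V_A$. So both notions are computed correctly in $V_A$ when
$a$, $\varphi$ and $U\cap V_A$ belong to $V_A$.

Let $u\in\cU_\delta$, where $\delta\in A$ and $A\cap\delta=A^\delta_\nu$.
An \emph{$A$-test for $u$} is the value of a
$\PP_{A^\delta_{\nu+1}}$-name $\dot X$ for a subset of $\omega$ such that
\begin{equation}\label{test}
\Vdash_{\PP_\delta}\text{``$\dot X$ meets every member of
$u\cap V_{\gamma(A\cap\delta)}$''}.
\end{equation}
This notion depends only on $A\cap\delta$. An \emph{$A$-test for $\bar u$}
is a product $X=\prod_{l\in e}X_l$ in which each $X_l$ is an $A$-test for
$u_l$. Tests lie in $V_{\gamma(A)}$, though in general not in $V_A$. Our
principle is the following.

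\begin{conds}
\item[$\HH(A)$:] \emph{For every finite $e$ and $\bar u\in\cU(A)^e$, each
$a\subseteq\omega^e$ in $V_A$ which is disjoint from some $A$-test for
$\bar u$ is $\bar u$-small.}
\end{conds}

There is a matching property of ultrafilters. An ultrafilter $U$ of
$V_\xi$, where $\xi\ge\gamma(A)$, is \emph{tame at $A$} if
$U\cap V_A\in V_A$ and
\begin{conds}
\cond{tame} whenever $\bar u\in\cU(A)^e$, $\varphi\in V_A$ is
$\bar u$-large along $U$ and $X$ is an $A$-test for $\bar u$, we have
$\{k:\varphi_k\cap X\ne\emptyset\}\in U$.
\end{conds}
This depends only on $U\cap V_{\gamma(A)}$. A coherent $\PP_\xi$-name is
\emph{tame} if it is forced to be tame at every $A^\xi_\nu$.

\begin{Thm}\label{pres}
Let $\theta\le\omega_2$. Suppose that, for every even stage $\xi<\theta$,
all members of $\cU_\xi$ are tame. Then $\PP_\theta$ forces $\HH(A)$ for
every support $A\subseteq\theta$.
\end{Thm}

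Two lemmas precede the proof. The first shows that the supply of tame names
does not run out, and the second handles the even stages.

\begin{Lemma}\label{exist}
Let $\xi$ be a stage such that $\HH(A^\xi_\nu)$ is forced for all $\nu$.
Then there is a tame $\PP_\xi$-name.
\end{Lemma}

\begin{proof}
Write $A_\nu=A^\xi_\nu$. We choose $\PP_{A_\nu}$-names for an increasing
sequence of ultrafilters $U_\nu$ of $V_{A_\nu}$. At $0$ and at limits, take
any ultrafilter extending the earlier ones. Given $U_\nu$, let $\mathcal E$
be the family of all sets $\{k:\varphi_k\cap X\ne\emptyset\}$ such that,
for some $\bar u$, the sequence $\varphi\in V_{A_\nu}$ is $\bar u$-large
along $U_\nu$ and $X$ is an $A_\nu$-test for $\bar u$. Condition
\eqref{test} is decided in $V$, so $\mathcal E\in V_{A_{\nu+1}}$ by
\eqref{next}.

We claim that $U_\nu\cup\mathcal E$ has the finite intersection property.
Let $Y\in U_\nu$, and let $\varphi^r,\bar u^r,X^r$ for $r<n$ be as above,
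with pairwise disjoint index sets. Let $\bar u$ be the concatenation of the
$\bar u^r$, and put
\[
a=\bigcup_{k\in Y}\ \prod_{r<n}\varphi^r_k\in V_{A_\nu}.
\]
Given a countable $E$, choose successively tuples $\bi^r$ which witness
largeness of $\varphi^r$ and avoid both $E$ and the earlier tuples. For
every $m$, some $k\in Y$ satisfies
$\varphi^r_k\cap\Bx(\bar u^r,\bi^r,m)\ne\emptyset$ for all $r<n$. Hence $a$
is $\bar u$-large. By $\HH(A_\nu)$ it meets $\prod_rX^r$, which proves the
claim.

Let $U_{\nu+1}$ extend $U_\nu\cup\mathcal E$. The natural name for
$\bigcup_\nu U_\nu$ is coherent and tame.
\end{proof}

\begin{Lemma}\label{tree}
Let $B\subseteq\xi$ be a support for which $\HH(B)$ holds, and work in
$V_\xi$. Let $J$ be finite and let $U_j$, $j\in J$, be tame at $B$. Let
$X=\prod_{l\in e}X_l$ be a $B$-test for $\bar u\in\cU(B)^e$, and let
$\langle c_t:t\in[J\times\omega]^{<\omega}\rangle\in V_B$ be a family of
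subsets of $\omega^e$. Suppose that $T\subseteq[J\times\omega]^{<\omega}$
and that, for all $t\in T$ and $j\in J$,
\begin{conds}
\cond{T1} $c_t\cap X=\emptyset$;
\cond{T2} $\{k:t+(j,k)\in T\}$ meets every member of
$U_j\cap V_{\gamma(B)}$.
\end{conds}
Then for almost all $\bi$ the following holds. For each $s\in T$ there are
$m$ and a condition $(J,S)\in\LL(\langle U_j:j\in J\rangle)$ with stem $s$
such that $c_t\cap\Bx(\bar u,\bi,m)=\emptyset$ for all $t\in S$.
\end{Lemma}

\begin{proof}
We consider pairs $(t,w)$, where $t\in[J\times\omega]^{<\omega}$ and $w$ is
a partial function from $e$ to $\omega$. For a set $\Delta$ of such pairs
and $d\subseteq e\setminus\mathrm{dom}(w)$, let
\[
\Delta(t,w,d)=\{v\in\omega^d:(t,w\cup v)\in\Delta\}.
\]
Define an increasing sequence of sets $\Delta_\alpha$, with unions at
limits. Let $\Delta_0=\{(t,w):w\in c_t\}$. To obtain $\Delta_{\alpha+1}$,
add to $\Delta_\alpha$ each pair $(t,w)$ such that, for some
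$d\subseteq e\setminus\mathrm{dom}(w)$, either
\begin{conds}
\cond{R1} $\Delta_\alpha(t,w,d)$ is $(\bar u\res d)$-large, or
\cond{R2} for some $j\in J$, the sequence
$\langle\Delta_\alpha(t+(j,k),w,d):k\in\omega\rangle$ is
$(\bar u\res d)$-large along $U_j$.
\end{conds}
This recursion takes place in $V_B$. Let $\Delta$ be its eventual value.

\begin{Claim}\label{safe}
If $t\in T$ and $w(l)\in X_l$ for all $l\in\mathrm{dom}(w)$, then
$(t,w)\notin\Delta$.
\end{Claim}

Suppose not, and take a counterexample $(t,w)$ which enters as early as
possible. By \eqref{T1} it is not in $\Delta_0$, so it enters at some step
$\alpha+1$. If \eqref{R1} holds, then $\HH(B)$ gives
$v\in\prod_{l\in d}X_l$ with $(t,w\cup v)\in\Delta_\alpha$. If \eqref{R2}
holds, then by tameness
\[
\Bigl\{k:\Delta_\alpha(t+(j,k),w,d)\cap\prod_{l\in d}X_l\ne\emptyset\Bigr\}
\in U_j\cap V_{\gamma(B)},
\]
and by \eqref{T2} this set contains some $k$ with $t+(j,k)\in T$. In both
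cases $\Delta_\alpha$ contains a counterexample. This proves the claim.

No pair outside $\Delta$ satisfies \eqref{R1} or \eqref{R2} for $\Delta$.
There are only countably many pairs. So for almost all $\bi$, writing $b_l$
for $b^{u_l}_{i_l}$, we have the following for all $(t,w)\notin\Delta$, all
$d\subseteq e\setminus\mathrm{dom}(w)$, all $j\in J$ and all sufficiently
large $m$:
\begin{gather}
\Delta(t,w,d)\cap\prod_{l\in d}(b_l\setminus m)=\emptyset,\label{N1}\\
\Bigl\{k:\Delta(t+(j,k),w,d)\cap\prod_{l\in d}(b_l\setminus m)=\emptyset
\Bigr\}\in U_j.\label{N2}
\end{gather}
Fix such $\bi$ and let $s\in T$. By Claim~\ref{safe},
$(s,\emptyset)\notin\Delta$. Choose $m$ such that \eqref{N1} holds for
$(s,\emptyset)$ and all $d\subseteq e$. Let $\Sigma$ be the set of partial
functions $w$ with $w(l)\in b_l\setminus m$ for all $l\in\mathrm{dom}(w)$,
and put
\[
S=\{t\in[J\times\omega]^{<\omega}:t\supseteq s\text{ and }
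(t,w)\notin\Delta\text{ for all }w\in\Sigma\}.
\]
Then $s\in S$, and $c_t\cap\Bx(\bar u,\bi,m)=\emptyset$ for $t\in S$.

It remains to check \eqref{L2}. Suppose that $t\in S$ and that, for all $k$
in a set from $U_j$, there is $w_k\in\Sigma$ with
$(t+(j,k),w_k)\in\Delta$. Shrink this set so that all $w_k$ have the same
domain and each function $k\mapsto w_k(l)$ is either constant or tends to
infinity along $U_j$. Let $w\in\Sigma$ be the constant part and $d$ the set
of the remaining coordinates. Then $(t,w)\notin\Delta$, but \eqref{N2}
fails for every value of $m$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pres}]
We use induction on $\gamma(A)$. Let $a\in V_A$ be disjoint from an
$A$-test $X=\prod_lX_l$ for $\bar u$. We must show that $a$ is
$\bar u$-small. This is trivial if $A$ contains no stage, since then
$\bar u$ is empty.

\smallskip
\emph{Case 1: $A$ has no largest element.} Let $\dot a$ be a $\PP_A$-name
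for $a$, let $\dot X$ be the given name for $X$, and let
$p\in G\cap\PP_{\gamma(A)}$ force $\dot a\cap\dot X=\emptyset$. Choose
$\zeta<\gamma(A)$ such that $p\in\PP_\zeta$ and all $u_l$ are in
$\cU(A\cap\zeta)$. The set
\[
\hat a=\{w:\text{some }q\in\PP_A\text{ with }q\res\zeta\in G
\text{ forces }w\in\dot a\}
\]
contains $a$ and lies in $V_{A\cap\zeta}$. Suppose $w\in\hat a\cap X$, with
witness $q$. Some $r\in G\cap\PP_\zeta$ below $p$ and $q\res\zeta$ forces
$w\in\dot X$. Since $r$ is compatible with $q$, this contradicts the choice
of $p$. So $\hat a\cap X=\emptyset$, and $\hat a$ is small by
$\HH(A\cap\zeta)$.

\smallskip
In the other two cases let $\xi=\max A$ and $B=A\cap\xi$. Let
$\dot a\in V_B$ be a $(\QQ_\xi\cap V_B)$-name for $a$. We have
$X\in V_\xi$. Fix $p\in G(\xi)$ which forces $\dot a\cap X=\emptyset$ over
$V_\xi$.

\smallskip
\emph{Case 2: $\xi$ is odd.} Then $\QQ_\xi\in V_B$. So the set of all $w$
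such that some $q\le p$ forces $w\in\dot a$ lies in $V_B$. It contains $a$
and is disjoint from $X$. By $\HH(B)$ it is small.

\smallskip
\emph{Case 3: $\xi$ is even.} Split the index set of $\bar u$ as
$e\cup e^*$, where $l\in e^*$ if and only if $u_l\in\cU_\xi$. Let $J=J^p$.
For finite $t\subseteq J\times\omega$ define, in $V_B$,
\[
a_t=\{w:\text{some }q\in\QQ_\xi\cap V_B\text{ with }J^q\supseteq J
\text{ and }s^q\res J=t\text{ forces }w\in\dot a\}.
\]
By Lemma~\ref{basic}(a), $a_t\cap X=\emptyset$ for $t\in T^p$. Also,
\begin{conds}
\cond{catch} if $w\in a$, then $w\in a_{s^r\res J}$ for all sufficiently
strong $r\in G(\xi)$.
\end{conds}
Indeed, let $q\in G(\xi)\cap V_B$ with $J^q\supseteq J$ force $w\in\dot a$.
For $r\le q$ the condition $q_{s^r\res J^q}$ is a witness.

Let $J'$ be the disjoint union of $J$ and $e^*$, and attach the ultrafilter
$U_{u_l}$ to $l\in e^*$. Since $B$ is a term of the chain on $\xi$, all the
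ultrafilters attached to $J'$ are tame at $B$. We regard a function
$w^*\in\omega^{e^*}$ as a subset of $e^*\times\omega$. For finite
$t\subseteq J'\times\omega$ let
\[
c_t=\{w\in\omega^e:w\cup w^*\in a_{t\res J}\text{ for some }
w^*\in\omega^{e^*}\text{ with }w^*\subseteq t\}.
\]
Let $T$ consist of those $t$ for which $t\res J\in T^p$ and $k\in X_l$
whenever $(l,k)\in t\res e^*$. Then \eqref{T1} holds for the test
$\prod_{l\in e}X_l$. Condition \eqref{T2} holds by \eqref{L2} for $j\in J$
and by \eqref{test} for $j\in e^*$. So Lemma~\ref{tree} applies to $J'$ and
$\bar u\res e$. Let $E$ be the countable set it provides, enlarged by all
$i$ such that $(u,i)\in J$ for some $u$.

Fix an injective $\bi\in(\lambda\setminus E)^{e\cup e^*}$, and identify
$l\in e^*$ with the coordinate $(u_l,i_l)$ of $\QQ_\xi$. These coordinates
are distinct and lie outside $J$. Consider any $q\le p$ with
$J^q\supseteq J'$. Put $s=s^q\res J\in T$ and $v=s^q\res e^*$. Take $m$ and
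$S$ for $s$ and $\bi\res e$ from Lemma~\ref{tree}, and increase $m$ so that
$v\subseteq e^*\times m$. Then
\[
q'=\bigl(J^q,\ \{t\in T^q:(t\res J')\setminus v\in S\}\bigr)
\]
is a condition below $q$ with the same stem. By density, $G(\xi)$ contains
a condition $q'$ of this form. Let $m,S,v$ be its data.

Suppose that $w\cup w^*\in a\cap\Bx(\bar u,\bi,m)$, where $w\in\omega^e$
and $w^*\in\omega^{e^*}$. By \eqref{catch} there is $r\le q'$ in $G(\xi)$
with $w^*\subseteq s^r$ and $w\cup w^*\in a_{s^r\res J}$. The set
$t=(s^r\res J')\setminus v$ belongs to $S$ and contains $w^*$. Hence
$w\in c_t$, contrary to the choice of $S$. Thus
$a\cap\Bx(\bar u,\bi,m)=\emptyset$, and $a$ is $\bar u$-small.
\end{proof}

\section{The almost disjointness number}\label{mad}

We now specify the even stages.
\begin{conds}
\cond{choice} $\cU_\xi$ consists of one distinguished tame name $d_\xi$
together with all tame $\PP_\xi$-names, up to forced equality, which are
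forced to be generated by $\aleph_1$ sets.
\end{conds}
The name $d_\xi$ exists by Theorem~\ref{pres} for $\theta=\xi$ and
Lemma~\ref{exist}. By Lemma~\ref{sub}(a),
$|\cU_\xi|\le\lambda^{\aleph_1}=\lambda$. So the recursion can be carried
out, and $\HH(A)$ is forced for all supports $A$.

\begin{Thm}\label{alarge}
Whatever posets are used in \eqref{odd}, $\PP$ forces $\fb\ge\aleph_2$ and
$\fa=\fc=\lambda$.
\end{Thm}

Fix a $\PP$-name which is forced to be an infinite mad family $\cA$. A
\emph{grid} is a sequence $Z=\langle(Z_n,a_n):n\in\omega\rangle$ in which
the $a_n$ are distinct members of $\cA$ and $Z_n$ is an infinite subset of
$a_n$. Let $Z_n(k)$ be the $k$-th element of $Z_n$.

For a support $A$, let $\eta=\eta(A)$ be the least even stage with
$A^\eta_0=A$. Put $D=U_{d_\eta}$ and $x=b^{d_\eta}_0$. To a grid $Z\in V_A$
we associate
\begin{align*}
W&=\{Y\in\mathcal P(\omega)\cap V_\eta:
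\{(n,k):Z_n(k)\in Y\}\in D\otimes D\},\\
C_m&=\{Z_n(k):n,k\in x,\ m\le n<k\}\qquad(m\in\omega).
\end{align*}
Then $W$ is an ultrafilter of $V_\eta$, and $W\cap V_A$ is computed in
$V_A$ from $Z$ and $D\cap V_A$. The $C_m$ form a decreasing sequence of
infinite sets in $V_{A\cup\{\eta\}}$.

\begin{Lemma}\label{step}
{\rm(a)} Every member of $W$ contains some $C_m$.

{\rm(b)} $W$ is tame at $A$.

{\rm(c)} There is a grid $Z'$ with $Z'_n\subseteq^*C_m$ for all $n$ and
$m$.
\end{Lemma}

\begin{proof}
(a) This is Lemma~\ref{basic}(b).

(b) Let $\bar u\in\cU(A)^e$ and $\varphi\in V_A$, and let $X$ be an
$A$-test for $\bar u$. Suppose that
$Y=\{k:\varphi_k\cap X=\emptyset\}\in W$. Take an infinite
pseudo-intersection $C\in V_{A\cup\{\eta\}}$ of the $C_m$. By (a) we may
assume $C\subseteq Y$. Then $\bigcup_{k\in C}\varphi_k$ is disjoint from
$X$, so it is $\bar u$-small by $\HH(A\cup\{\eta\})$. Thus for almost all
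$\bi$ there is $m$ such that
$\{k:\varphi_k\cap\Bx(\bar u,\bi,m)=\emptyset\}$ contains $C$. By (a) the
complement of this set is not in $W$. Hence $\varphi$ is $\bar u$-small
along $W$.

(c) Each $C_m$ has infinite intersection with $a_n$ for all
$n\in x\setminus m$. So it is not almost covered by finitely many members
of $\cA$. Given $a'_0,\dots,a'_{n-1}\in\cA$, take an infinite
pseudo-intersection $C$ of the sets
$C_m\setminus(a'_0\cup\dots\cup a'_{n-1})$. By maximality there is
$a'_n\in\cA$ such that $Z'_n=C\cap a'_n$ is infinite. Clearly $a'_n$ is
different from the earlier sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alarge}]
By Lemma~\ref{basic}(b), dominating reals are added cofinally often, so
$\fb\ge\aleph_2$. By Lemma~\ref{sub}(a), $\fc\le\lambda$. It remains to
show that $|\cA|\ge\lambda$.

Working in $V$, we define a function $\Phi$ as in \eqref{S3} by recursion
on the length of its argument. Call $\sigma=\langle A_\mu:\mu\le\nu\rangle$
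a \emph{play} if it is a continuous increasing sequence of supports with
$\Phi(\emptyset)\subseteq A_0$ and
$\Phi(\sigma\res(\mu+1))\subseteq A_{\mu+1}$ for $\mu<\nu$. To each play we
also attach a $\PP_{A_\nu}$-name which is forced to be a grid. We write
$Z^\mu$ for the grid attached to $\sigma\res(\mu+1)$.
\begin{itemize}
\item Fix a name for a grid $Z^0$. By Lemma~\ref{sub}(c) we may take it to
be a $\PP_A$-name for a support $A$. Let $\Phi(\emptyset)=A$.
\item Given a play $\sigma$ with last term $A_\nu$, choose a name for a
grid $Z^{\nu+1}$ as in Lemma~\ref{step}(c) for $A_\nu$ and $Z^\nu$. Let
$\Phi(\sigma)\supseteq A_\nu\cup\{\eta(A_\nu)\}$ be a support such that
this is a $\PP_{\Phi(\sigma)}$-name. Attach the name to all plays which
extend $\sigma$ by one term.
\item If $\nu$ is a limit, fix an increasing sequence
$\langle\mu_n:n\in\omega\rangle$ cofinal in $\nu$. Let the $n$-th pair of
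$Z^\nu$ be the first pair of $Z^{\mu_n+1}$ whose second component has not
been used yet. This definition can be carried out in $V_{A_\nu}$.
\end{itemize}
On all other arguments let $\Phi$ be empty.

Take $\delta$ from \eqref{S3}, and write $A_\nu=A^\delta_\nu$ and
$\eta_\nu=\eta(A_\nu)$. All sequences $\langle A_\mu:\mu\le\nu\rangle$ are
plays, and the $\eta_\nu$ form an increasing sequence below $\delta$. Let
$W_\nu$ and $C^\nu_m$ be associated to $A_\nu$ and $Z^\nu$.

We claim that, for $\mu<\nu$ and $m\in\omega$,
\begin{conds}
\cond{tower} $Z^\nu_n\subseteq^*C^\mu_m$ for all but finitely many $n$, and
for all $n$ if $\nu$ is a successor.
\end{conds}
Suppose this holds for $\nu$. Since
$C^\mu_m\in V_{A_{\mu+1}}\subseteq V_{\eta_\nu}$, it follows that
$C^\mu_m\in W_\nu$. Lemma~\ref{step}(a) and the choice of $Z^{\nu+1}$ then
give \eqref{tower} for $\nu+1$. At a limit $\nu$, the inclusion holds for
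all $n$ with $\mu_n\ge\mu$. This proves the claim.

Consequently $W_\mu\subseteq W_\nu$ for $\mu<\nu$, and $U=\bigcup_\nu W_\nu$
is an ultrafilter of $V_\delta$ generated by the sets $C^\nu_m$. Its trace
on $V_{A_\nu}$ is $W_\nu\cap V_{A_\nu}$, which has a $\PP_{A_\nu}$-name. As
$U\cap V_{\eta_\nu}=W_\nu$ and $\gamma(A_\nu)\le\eta_\nu$,
Lemma~\ref{step}(b) shows that $U$ is tame at $A_\nu$. All this is forced
by the trivial condition. By \eqref{choice}, some $u\in\cU_\delta$ is a
name for $U$.

Let $a\in\cA$. Choose a support $A$ with $\delta\in A$ and $a\in V_A$, and
let $A\cap\delta=A_\nu$. The sets $Z^{\nu+1}_0$ and $Z^{\nu+1}_1$ lie in
different members of $\cA$. So there are $n<2$ and $m$ such that $a$ is
disjoint from $Z^{\nu+1}_n\setminus m$. This set has a
$\PP_{A_{\nu+1}}$-name which is forced to be an infinite
pseudo-intersection of $W_\nu$. Hence it is an $A$-test for $u$. By
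$\HH(A)$, the set $a\cap b^u_i$ is finite for all but countably many
$i<\lambda$.

On the other hand, each $b^u_i$ has infinite intersection with some member
of $\cA$. Therefore $|\cA|\ge\lambda$.
\end{proof}

\section{The consistency of $\fa_g=\fa_e=\fa_p=\fa_T<\fa$}\label{small}

We now choose the odd iterands. By \eqref{odd}, the poset at stage $\xi$
may refer to only countably many earlier stages. So it cannot promise to
avoid all the objects added before $\xi$, as the usual posets for these
cardinals do. For functions and permutations we solve this by fixing most
of each object in advance and adding generically only a part that lives on
a set reserved for it. For compact sets no promise will be needed.

Let $B^*=A^{\omega_1}_0\cup\{\omega_1\}$ and $M=V_{B^*}$. The model $M$
contains $\lambda$ Laver reals. Let $O$ be the set of odd stages $\xi$ with
$B^*\subseteq A^\xi_0$. By \eqref{S2} it is unbounded in $\omega_2$. In
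$M$, fix distinct reals $y_\xi\in2^\omega$ and pairwise almost disjoint
infinite sets $R_\xi\subseteq\omega$ for $\xi\in O$. For $\xi\in O$ we let
\[
\QQ_\xi=\mathbb E_\xi\times\mathbb G_\xi\times\mathbb T_\xi,
\]
with the three $\sigma$-centered factors defined below. The first two
belong to $M$ and the third to $V_{A^\xi_0}$. The other odd iterands are
trivial. Note that the filter on each factor is generic over all of
$V_\xi$.

\medskip
We begin with functions. In $M$, fix pairwise eventually different
functions $p_\xi\in\omega^\omega$ for $\xi\in O$; for instance, let
$p_\xi(n)$ code $y_\xi\res n$. Let $p^-_\xi$ be the restriction of $p_\xi$
to $\omega\setminus R_\xi$. Conditions in $\mathbb E_\xi$ are pairs
$(s,\Lambda)$, where $s$ is a finite partial function from $R_\xi$ to
$\omega$ and $\Lambda\subseteq O$ is finite. We let
$(s',\Lambda')\le(s,\Lambda)$ if $s'\supseteq s$,
$\Lambda'\supseteq\Lambda$ and $(s'\setminus s)\cap p^-_\zeta=\emptyset$
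for all $\zeta\in\Lambda$.

\begin{Lemma}\label{ae}
$\PP$ forces $\fa_e\le\aleph_2$.
\end{Lemma}

\begin{proof}
$\mathbb E_\xi$ adds a function $h_\xi:R_\xi\to\omega$ which has finite
intersection with every $p^-_\zeta$. As the $R_\xi$ are almost disjoint,
the total functions $h_\xi\cup p^-_\xi$ are pairwise eventually different.
Suppose $g$ is eventually different from all of them, and take $\xi\in O$
with $g\in V_\xi$. Each $g\cap p^-_\zeta$ is finite. So every condition in
$\mathbb E_\xi$ can be extended by $(n,g(n))$ for any large enough
$n\in R_\xi$. By genericity $g\cap h_\xi$ is infinite, a contradiction.
\end{proof}

Next we build the group. Let $F$ be the free group on generators $x_\xi$,
$\xi\in O$. Free groups are residually finite. So for each $n$ there is a
homomorphism from the free group on the set $2^n$ to a finite group
$\Gamma_n$ which kills no nontrivial reduced word of length at most $n$.
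Enlarging the groups, we may assume that
\begin{equation}\label{growth}
|\Gamma_n|\ge n+\sum_{k<n}|\Gamma_k| .
\end{equation}
Let $\pi_n:F\to\Gamma_n$ send $x_\xi$ to the image of $y_\xi\res n$. If
$w\ne1$, then $\pi_n(w)\ne1$ for all large $n$.

We replace $\omega$ by the disjoint union $\Omega$ of the $\Gamma_n$. A
point $z\in\Gamma_n$ has \emph{level} $\ell(z)=n$. For $w\in F$ let $c_w$
be the permutation of $\Omega$ which acts on $\Gamma_n$ as left
multiplication by $\pi_n(w)$. We write $c_\xi$ for $c_{x_\xi}$.

A \emph{$\xi$-switch} is a pair $(z,z')\in\Omega^2$ with $\ell(z)\in R_\xi$
and $\ell(z')\ge\ell(z)$. It \emph{occupies} the levels $\ell(z)$ and
$\ell(z')$. Conditions in $\mathbb G_\xi$ are pairs $(s,K)$, where $s$ is a
finite set of $\xi$-switches, no two of which occupy a common level, and
$K\subseteq F$ is finite. We let $(s',K')\le(s,K)$ if $s'\supseteq s$,
$K'\supseteq K$ and $z'\ne c_w(z)$ for all $(z,z')\in s'\setminus s$ and
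$w\in K$.

Let $\Sigma_\xi$ be the generic set of switches. Let $\tau_\xi$ exchange
$z$ and $c_\xi^{-1}(z')$ for each $(z,z')\in\Sigma_\xi$ and fix all other
points. Put $f_\xi=c_\xi\circ\tau_\xi$, so that $f_\xi(z)=z'$ for
$(z,z')\in\Sigma_\xi$. Let $w\mapsto f_w$ be the homomorphism with
$x_\xi\mapsto f_\xi$.

\begin{Lemma}\label{cofin}
If $w\ne1$, then $f_w$ has only finitely many fixed points.
\end{Lemma}

\begin{proof}
After conjugating, we may assume that $w$ is cyclically reduced. Let $r$ be
its length and $\Lambda$ the set of indices of its letters. Call a word
\emph{short} if it has length at most $r+2$ and its indices lie in
$\Lambda$. Choose $N$ such that
\begin{conds}
\cond{G1} $\pi_n(v)\ne1$ for all $n\ge N$ and all nontrivial short reduced
words $v$;
\cond{G2} the sets $R_\xi\setminus N$, $\xi\in\Lambda$, are pairwise
disjoint;
\cond{G3} $z'\ne c_v(z)$ whenever $v$ is short, $\xi\in\Lambda$,
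$(z,z')\in\Sigma_\xi$ and $\ell(z)\ge N$.
\end{conds}

Consider the graph on $\Omega$ with an edge $z\to f_\xi(z)$ labelled $\xi$
for all $z\in\Omega$ and $\xi\in\Lambda$. It arises from the graph of
\emph{old} edges $z\to c_\xi(z)$ as follows. A switch
$(z,z')\in\Sigma_\xi$ with $z'\ne c_\xi(z)$ deletes the two old edges
\[
\varepsilon:\ z\to c_\xi(z)\qquad\text{and}\qquad
\varepsilon':\ c_\xi^{-1}(z')\to z',
\]
and it inserts the \emph{new} edges $z\to z'$ and
$c_\xi^{-1}(z')\to c_\xi(z)$. Each of these joins an endpoint of
$\varepsilon$ to an endpoint of $\varepsilon'$.

A fixed point of $f_w$ gives a closed walk of length $r$ which, read
cyclically, never traverses an edge and at once returns along it. Only
finitely many such walks visit a level below $N$. We show that there are no
others. Suppose the least level visited by such a walk is $n\ge N$.

By \eqref{G1} the walk uses a new edge. Since old edges preserve levels, it
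uses a new edge with an endpoint of level $n$. By the minimality of $n$,
every such edge of the walk comes from a switch $(z,z')$ with $\ell(z)=n$.
By \eqref{G2} there is only one such switch. Let $\varepsilon$ and
$\varepsilon'$ be the edges it deletes. By \eqref{G1} and \eqref{G3} their
four endpoints are distinct, and no walk of at most $r$ old edges leads
from an endpoint of $\varepsilon$ to an endpoint of $\varepsilon'$.

Reversing the walk if necessary, we may assume that it arrives at an
endpoint $z_0$ of $\varepsilon$ along a new edge. It then follows a
possibly empty stretch of old edges, and takes its next new edge at a point
$z_1$ of level $n$. By the previous paragraph, $z_1$ is also an endpoint of
$\varepsilon$.

If $z_1=z_0$, the stretch is empty by \eqref{G1}. The switch has only one
new edge at $z_0$, so the walk returns along the edge on which it came.
This is impossible. If $z_1\ne z_0$, the stretch followed by $\varepsilon$
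is a closed walk of old edges. Its label is reduced, because the stretch
does not use the deleted edge $\varepsilon$. This contradicts \eqref{G1}.
\end{proof}

\begin{Lemma}\label{ag}
Every permutation of $\Omega$ agrees with some $f_w$ at infinitely many
points. Hence $\PP$ forces $\fa_g,\fa_p\le\aleph_2$.
\end{Lemma}

\begin{proof}
On each level, $f_\xi^{\pm1}$ differs from $c_\xi^{\pm1}$ at no more than
two points. So $f_w$ differs from $c_w$ at no more than $2|w|$ points of
each level.

Suppose a permutation $g$ is eventually different from every $f_w$. By
\eqref{growth}, at least $n$ points $z\in\Gamma_n$ satisfy
$\ell(g(z))\ge n$. Therefore, for each finite $K\subseteq F$ and all large
$n$, there is $z\in\Gamma_n$ with
\[
\ell(g(z))\ge n\quad\text{and}\quad g(z)\ne c_w(z)\ \text{ for all }w\in K .
\]
Take $\xi\in O$ with $g\in V_\xi$. By what we just saw, every condition in
$\mathbb G_\xi$ can be extended by a switch $(z,g(z))$ of arbitrarily high
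level. By genericity $f_\xi$ agrees with $g$ infinitely often, a
contradiction.

By Lemma~\ref{cofin}, $\{f_w:w\in F\}$ is a cofinitary group of size
$\aleph_2$. We have shown that it is a maximal eventually different family
of permutations. In particular it is a maximal cofinitary group.
\end{proof}

Finally we turn to compact sets. The poset $\mathbb T_\xi$ will add compact
sets $K^\xi_i\subseteq\omega^\omega$ for $i\in\omega$. Let $A=A^\xi_0$. Let
$S_\xi$ be the set of values of those $\PP_A$-names $\dot y$ for elements
of $\omega^\omega$ such that, for some $p\in G\cap\PP_A$,
\[
p\Vdash_{\PP_\xi}\text{``$\dot y\notin K^\zeta_i$ for all
$\zeta\in O\cap\xi$ and $i\in\omega$''}.
\]
Then $S_\xi\in V_A$, and $S_\xi$ is disjoint from all the earlier compact
sets.

Conditions in $\mathbb T_\xi$ are pairs $(n,\sigma)$, where $\sigma$ is a
finite partial function from $S_\xi$ to $n$ and the points of its domain
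have distinct restrictions to $n$. We let $(n',\sigma')\le(n,\sigma)$ if
$n'\ge n$, $\sigma'\supseteq\sigma$ and
\begin{conds}
\cond{Tord} whenever $\sigma'(y')<n$, there is $y\in\mathrm{dom}(\sigma)$
with $\sigma(y)=\sigma'(y')$ and $y\res n=y'\res n$.
\end{conds}
Finitely many conditions with the same $n$ and the same set
$\{(y\res n,\sigma(y)):y\in\mathrm{dom}(\sigma)\}$ have a common extension.
So $\mathbb T_\xi$ is $\sigma$-centered. A new point can always be given
the value $n$, at the price of increasing $n$. Hence the generic function
is defined on all of $S_\xi$. Let $K^\xi_i$ be the closure of the preimage
of $i$. In larger models it is reinterpreted by its tree of initial
segments.

\begin{Lemma}\label{aT}
The nonempty sets $K^\xi_i$ form a partition of $\omega^\omega$ into
compact sets. Hence $\PP$ forces $\fa_T\le\aleph_2$.
\end{Lemma}

\begin{proof}
If $(n,\sigma)$ is in the generic filter and $i<n$, then by \eqref{Tord}
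\[
\{y\res n:y\in K^\xi_i\}=\{y\res n:\sigma(y)=i\}.
\]
So the sets $K^\xi_i$, $i\in\omega$, are compact and pairwise disjoint. Let
$K$ be a compact set added before $\xi$. As $K\cap S_\xi=\emptyset$, in any
condition $(n,\sigma)$ we can increase $n$ beyond $i$ and so far that no
$y\res n$ with $y\in\mathrm{dom}(\sigma)$ extends to a point of $K$. By
genericity $K^\xi_i\cap K=\emptyset$.

Suppose some $p\in G$ forces that $\dot y\in\omega^\omega$ lies in none of
the compact sets. By Lemma~\ref{sub}(c) and \eqref{S2}, there is $\xi\in O$
such that $p\in\PP_{A^\xi_0}$ and $\dot y$ is a $\PP_{A^\xi_0}$-name. Then
the value of $\dot y$ belongs to $S_\xi\subseteq\bigcup_iK^\xi_i$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{S} below, (S) holds. Let $\PP$ be the iteration given by
\eqref{choice} and the posets of this section. Theorem~\ref{alarge} yields
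$\fa=\fc=\lambda$ and $\fb\ge\aleph_2$. By Lemmas~\ref{ae}, \ref{ag}
and~\ref{aT}, the cardinals $\fa_e,\fa_g,\fa_p,\fa_T$ are at most
$\aleph_2$. They are at least $\aleph_2$, since
$\fb\le\nonM\le\fa_e,\fa_g,\fa_p$ (see \cite{BSZ}) and
$\fb\le\fd\le\fa_T$.
\end{proof}

\section{Obtaining (S)}\label{getS}

\begin{Lemma}\label{S}
{\rm CH} and $\diamondsuit(E^{\omega_2}_{\omega_1})$ imply {\rm(S)}.
\end{Lemma}

\begin{proof}
Let $H_\delta$ be the set of sequences of countable length of countable
subsets of $\delta$. By CH, $|H_\delta|\le\aleph_1$ for $\delta<\omega_2$.
If $\mathrm{cf}(\delta)>\omega$, then
$H_\delta=\bigcup_{\zeta<\delta}H_\zeta$. Fix a bijection
$\rho:H_{\omega_2}\times\omega_2\to\omega_2$, and code a function $\Phi$ as
in \eqref{S3} by the set $\{\rho(\sigma,\alpha):\alpha\in\Phi(\sigma)\}$.
For all $\delta\in E^{\omega_2}_{\omega_1}$ in some club, $\rho$ maps
$H_\delta\times\delta$ onto $\delta$ and the values of $\Phi$ on $H_\delta$
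are subsets of $\delta$. So a diamond sequence gives functions
$\Phi_\delta:H_\delta\to[\delta]^{\le\aleph_0}$ for
$\delta\in E^{\omega_2}_{\omega_1}$ such that each $\Phi$ satisfies
$\Phi\res H_\delta=\Phi_\delta$ for some $\delta$.

Using CH again, assign a countable set $B_\xi\subseteq\xi$ to each
successor stage $\xi$. Do this so that every countable subset of $\omega_2$
is assigned to $\aleph_2$ even and $\aleph_2$ odd stages.

We construct the chains by recursion on $\xi$, using Lemma~\ref{supports}.
Enumerate $\xi$ in order type $\omega_1$. Let $A^\xi_0\subseteq\xi$ be a
support, and take unions at limits. Let $A^\xi_{\nu+1}\subseteq\xi$ be a
support containing $A^\xi_\nu$, the $\nu$-th element of the enumeration,
and a new countable ordinal. If $\xi$ is a successor and $B_\xi$ is a
support, start with $A^\xi_0=B_\xi$. If $\xi\in E^{\omega_2}_{\omega_1}$,
require also that $\Phi_\xi(\emptyset)\subseteq A^\xi_0$ and
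$\Phi_\xi(\langle A^\xi_\mu:\mu\le\nu\rangle)\subseteq A^\xi_{\nu+1}$.
Since limit ordinals are even, \eqref{S1}--\eqref{S3} hold.
\end{proof}

\section{Consequences and open problems}\label{end}

Theorem~\ref{main} has the following consequences.

(1) ZFC proves no inequality in either direction between $\fa$ and any of
$\fa_g$, $\fa_e$, $\fa_p$, $\fa_T$. The random and Cohen models give the
other direction.

(2) For $\fa_T<\fa$, the values $\fa_T=\aleph_2$ and $\fa=\fc=\aleph_3$ are
the least possible. Indeed, $\fd\le\fa_T$, and J.~Pelayo G\'omez \cite{PG}
proved that $\fd=\aleph_1$ implies $\fa=\aleph_1$.

(3) An eventually different family is \emph{Van Douwen} if every infinite
partial function agrees with one of its members infinitely often. Together
with the columns, such a family is mad on $\omega\times\omega$. So in our
model no Van Douwen family has size $\fa_e$.

The argument in (2) does not apply to the other three cardinals, which can
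be smaller than $\fd$.

\begin{Problem}
Is $\fa_g=\aleph_1<\fa$ or $\fa_e=\aleph_1<\fa$ consistent?
\end{Problem}

We used that every stage is the union of an $\omega_1$-chain of countable
sets. This limits the length of the iteration to $\omega_2$.

\begin{Problem}
Can $\aleph_2$ be replaced in Theorem~\ref{main} by an arbitrary larger
regular cardinal?
\end{Problem}

\end{document}
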